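\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\burn}{\underline{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sI}{\mathscr{I}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
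\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-Abelian Primes of the Burnside Tambara Functor\\ and the Telescopic Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find a family of prime ideals of the Burnside Tambara functor that the $T(h)$-local sphere detects and the $K(h)$-local sphere does not, at every prime $p$ and every height $h\geq 3$. It follows that the telescopic cohomology of $BG$ is rationally detected on Abelian subgroups exactly when the Sylow $p$-subgroups of $G$ are Abelian. We also show that the kernel of $\pi_0\Sph_{T(h)}\to\pi_0\Sph_{K(h)}$ contains explicit non-nilpotent elements, and that $\QQ\otimes\pi_0\Sph_{T(h)}$ has infinitely many idempotents.

\medskip\noindent
\emph{Keywords:} Tambara functor, Burnside ring, telescope conjecture, character theory. \emph{MSC 2020:} 55P42, 19A22, 55P91, 19D55.
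\end{abstract}

\section{Introduction}

This paper studies which primes of the Burnside Tambara functor are visible to telescopic cohomology, continuing work of Calle--Ginnett \cite{CG}, Hopkins--Kuhn--Ravenel \cite{HKR}, and Burklund--Hahn--Levy--Schlank \cite{BHLS}. Let $G$ be a finite group and $R$ a commutative ring spectrum. The rings $R^0(BH)$ for $H\leq G$ form a Tambara functor, which receives a map from the Burnside Tambara functor $\burn_G$. We write $\sI_R$ for the kernel. Calle and Ginnett attach a prime ideal $\fp_{C,q}$ of $\burn_G$ to each subgroup $C$ and each characteristic $q$, and there are no other primes \cite{CCMQSV}. The subgroups $C$ with $\sI_R\subseteq\fp_{C,0}$ are the ones that any character theory for $R$ has to use.

For Lubin--Tate theory of height $h$ these are the Abelian $p$-groups of rank at most $h$ \cite{HKR}, and the same holds for the $K(h)$-local sphere \cite{MNN}. For the $T(h)$-local sphere, the recent determination of the Balmer spectrum of finite $G$-spectra \cite{BHLM,OAI} gives an upper bound, but that bound allows non-Abelian groups (Remark~\ref{rmk:upper}). The two spheres differ for $h\geq2$ by the disproof of the telescope conjecture \cite{BHLS}. To our knowledge it has remained open whether the difference can be seen by character theory, or in $\pi_0$ modulo nilpotent elements. On the $K(h)$-local side, $\pi_0\Sph_{K(h)}$ is $\ZZ_p$ modulo nilpotents \cite{CSY2}, and its rationalization is $\QQ_p$ \cite{BSSW}.

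We show that the difference can be seen in both ways. A finite $p$-group $G$ has a \emph{cardinality} $|BG|\in\pi_0\Sph_{T(h)}$ \cite{CSY1}, whose image in Lubin--Tate theory is $\#\Hom(\ZZ^h,G)/\#G$ (see \cite{BMCSY2}). For $h\geq3$ and $a\geq0$, put
\[
\Gamma_a=\langle x,y,z\mid [x,y]=z^{p^a},\ [x,z]=[y,z]=1\rangle\times\ZZ^{h-3}.
\]
Thus $\Gamma_0$ is the product of the integral Heisenberg group and a lattice. We prove that the telescopic sphere has further characters, in which $\Gamma_a$ replaces $\ZZ^h$.

\begin{theorem}[Theorem~\ref{thm:main} and Corollaries~\ref{cor:primes}--\ref{cor:idem}]
Let $p$ be any prime and $h\geq3$. For every $a\geq0$, the rule
\[
|BG|\longmapsto \#\Hom(\Gamma_a,G)/\#G
\]
defines a ring homomorphism to $\ZZ$ from the subring of $\pi_0\Sph_{T(h)}$ generated by the cardinalities of finite $p$-groups. Moreover, for any finite group $G$:
\begin{enumerate}
\item[(i)] if a $p$-subgroup $C\leq G$ is a quotient of some $\Gamma_a$, then $\sI_{\Sph_{T(h)}}\subseteq\fp_{C,0}$;
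\item[(ii)] restriction to the Abelian subgroups is injective on $\QQ\otimes\Sph_{T(h)}^0(BG)$ if and only if $G$ has Abelian Sylow $p$-subgroups.
\end{enumerate}
Finally, $|BC_p|-p^{h-1}$ is nilpotent in $\pi_0\Sph_{K(h)}$ but not in $\pi_0\Sph_{T(h)}$, and $\QQ\otimes\pi_0\Sph_{T(h)}$ has infinitely many idempotents.
\end{theorem}

Figure~\ref{fig} shows the case of the quaternion group.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=2.3,yscale=0.8]
\node[draw] (Q) at (0,0) {$\fp_{Q_8,0}$};
\node (i) at (1,1) {$\fp_{\langle i\rangle,0}$};
\node (j) at (1,0) {$\fp_{\langle j\rangle,0}$};
\node (k) at (1,-1) {$\fp_{\langle k\rangle,0}$};
\node (z) at (2,0) {$\fp_{C_2,0}$};
\node (o) at (3,0) {$\fp_{1,0}$};
\foreach \x in {i,j,k}{\draw[->] (Q)--(\x); \draw[->] (\x)--(z);}
\draw[->] (z)--(o);
\end{tikzpicture}
\caption{\textbf{The primes of $\burn_{Q_8}$ in characteristic zero.} Arrows are inclusions. For $p=2$ and $h\geq3$, all six primes contain $\sI_{\Sph_{T(h)}}$, while the boxed one does not contain $\sI_{\Sph_{K(h)}}$.}
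\label{fig}
\end{figure}

The proof starts from a relation among cardinalities and applies the Tambara norm to a large cyclic group $C_{p^k}$. We transport the result to the $K$-theory of Lubin--Tate theory of height $h-1$, twisted by an automorphism $g$ close to the identity. We then pair it with a one-form on the $p^k$-torsion of the formal group. The trace of a function on this scheme is divisible by $p^k$, but the trace of a one-form need not be, so the pairing recovers the trace of $g$ at a single torsion point. The groups $\Gamma_a$ appear because a matrix close to the identity on one lattice can be close to a transvection on a sublattice, as in Gross's quasi-canonical liftings \cite{Gross}.

The idea of detecting telescopic classes through a Lichtenbaum--Quillen theorem for a nearly trivial automorphism is due to \cite{BHLS}. Our proof of such a theorem follows the plan of Hahn--Wilson \cite{HW}, and the passage from cardinalities to $K$-theory is due to Ben-Moshe--Carmeli--Schlank--Yanovski \cite{BMCSY2}.

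\subsection*{Outline.}
Section~\ref{sec:back} fixes notation and states the results we quote. Section~\ref{sec:LQ} proves a Lichtenbaum--Quillen theorem with bounds independent of $g$. In Section~\ref{sec:forms} we use it to show that one-forms survive $T(h)$-localization to high $p$-adic precision. Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:further} lists what remains open.

\section{Background: Tambara Ideals, Cardinalities, and Twisted TR}\label{sec:back}

All spectra are $p$-local, $\otimes$ is the smash product, and commutative means $E_\infty$. A spectrum is \emph{bounded by $d$} if its homotopy vanishes above degree $d$. We use the following observation several times.

\begin{lemma}\label{lem:bock}
Suppose $v\colon\Sigma^iM\to M$, with $i\geq0$, acts locally nilpotently on $\pi_*M$. If its cofiber is bounded by $d$, then so is $M$.
\end{lemma}
\begin{proof}
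A nonzero class above degree $d$ has a nonzero $v$-power multiple in the kernel of $v$. That multiple is the boundary of a class of still higher degree in the cofiber.
\end{proof}

\subsection{The Burnside Tambara functor and Borel cohomology}

For $I\leq H$, let $\varphi^I\colon A(H)\to\ZZ$ be the mark homomorphism on the Burnside ring. The ideal $\fp_{C,0}$ consists, at level $H$, of the elements killed by $\varphi^I$ for all $I\leq H$ that are subconjugate to $C$ \cite[\S3]{CG}.

\begin{definition}
For a finite group $C$, with M\"obius function $\mu$ on its subgroup lattice, put
\[
b_C=\sum_{K\leq C}\mu(K,C)\,\#K\,[C/K]\in A(C).
\]
\end{definition}

The mark of $b_C$ is $\#C$ at $C$ and zero elsewhere. Hence $x\,b_C=\varphi^C(x)\,b_C$ for all $x\in A(C)$.

\begin{lemma}\label{lem:support}
We have $\sI_R\subseteq\fp_{C,0}$ if and only if $b_C$ has infinite order in $R^0(BC)$.
\end{lemma}
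\begin{proof}
No nonzero multiple of $b_C$ lies in $\fp_{C,0}$, which gives one direction. Conversely, suppose that $\sI_R\not\subseteq\fp_{C,0}$. After restricting and conjugating, there are $I\leq C$ and $x\in\sI_R(G/I)$ with $\varphi^I(x)\neq0$. The norm ${\rm N}_I^C(x)$ has mark $\varphi^I(x)$ at $C$ \cite[\S3]{CG}. So $\sI_R$ contains ${\rm N}_I^C(x)\,b_C=\varphi^I(x)\,b_C$.
\end{proof}

Let $\underline R$ be the Borel equivariant spectrum of $R$. The idempotent $b_C/\#C$ splits off $\QQ\otimes\pi_0\Phi^C\underline R$ from $\QQ\otimes R^0(BC)$. So the conditions of the lemma also say that $\QQ\otimes\Phi^C\underline R\neq0$.

\begin{lemma}\label{lem:rank}
If $P=C_p^{m+1}$, then $b_P$ has finite order in $(L_m^f\Sph)^0(BP)$.
\end{lemma}
\begin{proof}
By \cite{BHNNNS}, there is a finite $P$-spectrum $Z$ whose underlying spectrum has type greater than $m$ and for which $\Phi^PZ$ has type zero. Then $Z\otimes\underline{L_m^f\Sph}$ is Borel complete with zero underlying spectrum, so it vanishes. Now apply $\QQ\otimes\Phi^P$.
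\end{proof}

\begin{remark}\label{rmk:upper}
The same proof applies to the finite spectra constructed in \cite[Theorem~1.3]{BHLM} and \cite{OAI}. It shows that a $p$-group $C$ with $\sI_{\Sph_{T(h)}}\subseteq\fp_{C,0}$ has a subnormal series of length at most $h$ with cyclic quotients. We will not need this.
\end{remark}

\subsection{Cardinalities and algebraic $K$-theory}

A \emph{finite $p$-groupoid} is a finite disjoint union of classifying spaces of finite $p$-groups. A map $q\colon\mathcal X'\to\mathcal X$ of these has an integration map $\int_q$ in $\Sph_{T(h)}$-cohomology, and we put $|q|=\int_q1\in\Sph_{T(h)}^0(\mathcal X)$. Integration is compatible with composition, base change and products, and for a covering it is the transfer \cite{CSY1}. In particular,
\[
|BG|\,|BH|=|B(G\times H)|\qquad\text{and}\qquad\int_{BG}[G/H]=|BH|.
\]
By \cite[\S3.4]{CSY1}, the $C_p$-equivariant $p$th power of $|q|$ is $|q\wr C_p|$. Let $\Lambda=C_{p^k}$. Iterating and restricting along $\Lambda\leq C_p\wr\dots\wr C_p$, we obtain
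\begin{equation}\label{eq:norm}
{\rm N}_1^\Lambda|BG|=|B(G\wr\Lambda)\to B\Lambda|.
\end{equation}

We need two theorems about $K$-theory.

\begin{theorem}[Purity \cite{LMMT,CMNN}]\label{thm:purity}
If $i\geq2$ and an associative ring spectrum $R$ is acyclic for $T(i)$ and $T(i-1)$, then $L_{T(i)}K(R)=0$.
\end{theorem}

\begin{theorem}[Descent \cite{CMNN,BMCSY1,BMCSY2}]\label{thm:descent}
Let $\mathcal C$ be an idempotent complete stable $\infty$-category with $L_{h-1}^f$-local mapping spectra. For a finite $p$-groupoid $\mathcal X$, the map
\[
L_{T(h)}K(\mathcal C^{\mathcal X})\longrightarrow L_{T(h)}K(\mathcal C)^{\mathcal X}
\]
is an equivalence. If $\mathcal C$ has colimits indexed by $\pi$-finite $p$-spaces, these equivalences carry the left Kan extension $q_!$ to $\int_q$.
\end{theorem}

The last sentence expresses the higher semiadditivity of the functor $L_{T(h)}K$ on such categories.

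\subsection{Twisted TR}

We recall the following from \cite{LM,CLMPZ,KMN}. Let $\mathcal D$ be a small stable $\infty$-category with an automorphism $g$. Subdividing the twisted cyclic bar construction gives $X_j=\THH(\mathcal D;g^{p^j})$ an action of $C_{p^j}$. The Tate diagonal gives equivariant Frobenius maps $\phi\colon X_j\to X_{j+1}^{tC_p}$. Put
\[
\TR(\mathcal D;g)=\fib\Big(\phi-{\rm can}\colon\prod_{j\geq0}X_j^{hC_{p^j}}\longrightarrow\prod_{j\geq0}(X_{j+1}^{tC_p})^{hC_{p^j}}\Big).
\]
These constructions are lax symmetric monoidal in $(\mathcal D,g)$, as the cyclic bar construction and the Tate diagonal are. The cyclotomic trace and the map $(\mathcal D^{hg},1)\to(\mathcal D,g)$ give a multiplicative map $K(\mathcal D^{hg})\to\TR(\mathcal D;g)$.

If $\mathcal D=\Perf(R)$, then $X_0=\THH(R;R_g)$, where $R_g$ is $R$ with one action twisted by $g$. More generally, every $R$-bimodule $M$ has a Frobenius
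\[
\phi_M\colon\THH(R;M)\longrightarrow\THH(R;M^{\otimes_Rp})^{tC_p}.
\]
Its source and target are exact in $M$. It is also cyclically invariant: for an $(R,R')$-bimodule $M$ and an $(R',R)$-bimodule $M'$, rotating the bar construction identifies $\phi_{M\otimes_{R'}M'}$ with $\phi_{M'\otimes_RM}$.

\begin{lemma}\label{lem:lift}
Let $R$ be connective and commutative. Then $\pi_0\TR(R;g)\to\pi_0X_0$ is onto. For a finite sequence $\mathbf y$ in $\pi_0\TR(R;g)$, the cokernel of $\pi_1(\TR(R;g)/\mathbf y)\to\pi_1(X_0/\mathbf y)$ is killed by $p$.
\end{lemma}
\begin{proof}
The spectrum $T'=\TR(R;g^p)$ has a residual $C_p$-action. It is the limit of a tower with layers $(X_j)_{hC_{p^{j-1}}}$ for $j\geq1$, so it is connective. The Tate orbit lemma \cite{NS} gives $(T')^{tC_p}\simeq X_1^{tC_p}$, since the tower is uniformly bounded below. Thus $\TR(R;g)$ is the pullback of $X_0\to(T')^{tC_p}\leftarrow(T')^{hC_p}$. Its map to $X_0$ has the connective fiber $T'_{hC_p}$, which proves the first claim. Modulo $\mathbf y$, the obstruction to lifting a class of degree one lies in the kernel of the norm on $\pi_0(T'/\mathbf y)_{C_p}$. This kernel is a Tate cohomology group of $C_p$.
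\end{proof}

\subsection{Lubin--Tate theory}

From now on $n=h-1\geq2$. Put $\kappa=\FF_{p^n}$, $W=W(\kappa)$ and $L=W[1/p]$. Let $E$ be the Lubin--Tate theory of the Honda formal group of height $n$ over $\kappa$, and let $e=\tau_{\geq0}E$. Then $e_*=E_0[u]$, where $|u|=2$ and $E_0=W[[u_1,\dots,u_{n-1}]]$. Choose the coordinate $x\in E^0(\CP)$ whose formal group law $F$ satisfies
\[
[p](x)=px+_Fu_1x^p+_F\dots+_Fu_{n-1}x^{p^{n-1}}+_Fx^{p^n}.
\]
Let $I=(u_1,\dots,u_{n-1})$. The reduction $F_0$ of $F$ to $E_0/I=W$ is a Lubin--Tate formal group for $L$. So $W$ acts on it, and its points of order $p$ have valuation $1/(p^n-1)$, where $p$ has valuation $1$.

Fix $\omega\in W$ whose residue generates $\kappa$ over $\FF_p$, and let $\Delta\leq W^\times$ be generated by $1+p^2\omega$. Every $g\neq1$ in $\Delta$ has the form
\begin{equation}\label{eq:g}
g=1+p^v\theta,\qquad\text{where the residue of $\theta$ generates $\kappa$ over $\FF_p$.}
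\end{equation}
The group $\Delta$ acts on the commutative ring spectra $E$ and $e$ \cite{GH}. Since $g$ lifts to the automorphism $[g]$ of $F_0$, the map $E_0\to W$ is $g$-invariant, and $g$ acts on $E^0(\CP)/I=W[[x]]$ through $[g]$.

Let $\Theta$ be the Pontryagin dual of the torsion points of $F_0$ over $\overline L$. It is a free $W$-module of rank one.

\begin{theorem}[\cite{HKR}]\label{thm:HKR}
For a finite group $G$, the module $E^*(BG)[1/p]$ is even and finitely generated projective over $E^*[1/p]$. The ring $E^0(BG)\otimes_{E_0}\overline L$ is naturally the ring of functions on the set $\Hom(\Theta,G)/G$ of conjugacy classes of continuous homomorphisms. An element of $A(G)$ takes at $\beta$ the value of its mark at the image of $\beta$.
\end{theorem}

Under this identification $g$ acts through $\Theta$. This holds for cyclic groups by the description of the action on $W[[x]]$. It then holds for Abelian groups by the K\"unneth theorem, and in general by naturality.

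Put $\bar e=e/(u_1,\dots,u_{n-1})$, so that $\bar e_*=W[u]$. The modules $\bar e$ and $\bar e/p^s$ have $e$-linear unital products \cite[Chapter~V]{EKMM}. For an $e$-module $M$, write $M_g$ for the bimodule $M\otimes_ee_g$. The bimodule $\pi_0\bar e_g=W$ is symmetric, so
\[
\pi_1\THH(e;\bar e_g)\cong\pi_1\THH(e;W)\cong\Omega^1_{E_0}\otimes_{E_0}W.
\]

\begin{definition}
Let $\nabla\colon E_0\to W$ be $\partial/\partial u_1$ followed by reduction modulo $I$. Define $\lambda\colon\pi_1\THH(e;\bar e_g)\to W$ to be the $W$-linear map with $\lambda(df)=\nabla f$.
\end{definition}

\section{A Uniform Lichtenbaum--Quillen Theorem}\label{sec:LQ}

In this section $g$ ranges over $\Delta\smallsetminus\{1\}$ and $X_j=\THH(e;g^{p^j})$. A bound is \emph{uniform} if it is independent of $g$ and $j$. As in \cite{HW}, we treat $\phi$ and ${\rm can}$ separately.

\begin{lemma}\label{lem:nak}
Let $M$ be an $X_j$-module on whose homotopy $p$ acts nilpotently. If $M\otimes_e\kappa$ is bounded by $d$, then so is $M$.
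\end{lemma}
\begin{proof}
We may assume $j=0$. We have $\kappa=e/(p,u_1,\dots,u_{n-1},u)$. By Lemma~\ref{lem:bock}, it is enough to show that $u$ is nilpotent in $\pi_*X_0$ and that each $u_i$ is nilpotent in $\pi_0X_0/p$.

The map $e\to X_0$ is homotopic to its composite with $g$. So $gx-x=\sum a_ix^i$ maps to zero in $X_0^*(\CP)=X_0^*[[x/u]]$, which means that $a_iu^i=0$ in $\pi_*X_0$ for all $i$. Some $a_i$ is a unit, because $g$ acts nontrivially on the Honda formal group.

Next, $\pi_0X_0$ is the quotient of $E_0$ by all differences $gf-f$. Over a domain that is a quotient of $\pi_0X_0/p$, the element $g$ therefore lifts to an automorphism of $F$. Endomorphisms are determined by their reductions to $\kappa$, so the ring $\ZZ_p[g]$ acts faithfully. By \eqref{eq:g}, its fraction field is $L$. If $F$ has height $i\leq n$ over the fraction field of the domain, then $L$ embeds in a division algebra of degree $i$ over $\QQ_p$. Hence $i=n$, and all the $u_1,\dots,u_{n-1}$ vanish in the domain.
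\end{proof}

The commutative ring spectrum $N=\kappa\otimes_e\kappa$ has finite total homotopy, with $\pi_0N=\kappa$. So as a $\kappa$-bimodule it is a finite extension of shifts of $\kappa$. Cyclic invariance gives $\THH(e;\kappa)\simeq\THH(\kappa;N)$. Recall also that $\pi_*\THH(\kappa)=\kappa[\mu]$ with $|\mu|=2$, and that the Frobenius of $\THH(\kappa)$ is an isomorphism in nonnegative degrees \cite{NS}.

\begin{proposition}\label{prop:segal}
The fiber of $\phi\colon X_j/p\to X_{j+1}^{tC_p}/p$ is uniformly bounded.
\end{proposition}
\begin{proof}
By exactness and multiplicativity, tensoring $\phi$ over $e$ with the perfect module $\kappa$ gives the Frobenius of the $e$-bimodule $\kappa$. This bimodule does not depend on the twist. Its Frobenius is that of the $\kappa$-bimodule $N$, which has bounded fiber by exactness. Now apply Lemma~\ref{lem:nak}.
\end{proof}

To treat ${\rm can}$, we construct an invariant class whose suspension is a power of $\mu$. Let $\mathcal A$ be the Steenrod algebra, with Milnor primitives $Q_i$, and write $\sigma\colon\Sigma R\to\THH(R)$ for the map given by the circle action.

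\begin{lemma}\label{lem:epsilon}
For every $d\geq0$ there are a nonzero finite spectrum $V'$, an integer $r$, and a class $\epsilon\in\pi_{2p^r-1}(\End(V')\otimes\tau_{\leq d}\Sph)$ with the following property. The image of $\sigma\epsilon$ in $\pi_*(\End(V')\otimes\THH(\FF_p))$ becomes a unit when $\mu$ is inverted.
\end{lemma}
\begin{proof}
The mod $p$ cohomology of $\tau_{\leq d}\Sph$ is finitely presented over $\mathcal A$ \cite{MR}. Write it as $\mathcal A\otimes_{\mathcal A(r-1)}M$, where $M$ is finite, vanishes in negative degrees, and has $M^0=\FF_p$. By \cite{Mitchell}, there is a finite $V'\neq0$ with $H^*V'$ free over $\mathcal A(r)$. Then $V'\otimes\tau_{\leq d}\Sph$ has free cohomology, so it is a sum of shifts of $H\FF_p$. Maps to it from shifts of $V'$ therefore correspond to $\mathcal A(r-1)$-linear maps $H^*V'\otimes M\to H^*V'$. Using the projection $M\to M^0$, we see that every $\mathcal A(r-1)$-linear endomorphism of $H^*V'$ lifts to $\pi_*(\End(V')\otimes\tau_{\leq d}\Sph)$.

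The element $Q_r$ is central in $\mathcal A(r)$, and $H^*V'$ is free over the Hopf subalgebra generated by $\mathcal A(r-1)$ and $Q_r$. So there is such an endomorphism $\epsilon$ with $[Q_r,\epsilon]=1$. It satisfies $[Q_i,\epsilon]=0$ for $i<r$.

By B\"okstedt's calculation, $\sigma\colon\Sigma H\FF_p\to\THH(\FF_p)$ is $\sum_ic_i\mu^{p^i}Q_i$ with all $c_i\neq0$. Thus $\sigma\epsilon=\sum_{i\geq r}\pm c_i\mu^{p^i}[Q_i,\epsilon]$. The first term is a nonzero scalar times $\mu^{p^r}$. The other terms have coefficients of negative degree in $H_*\End(V')$, so their sum is nilpotent.
\end{proof}

\begin{proposition}\label{prop:can}
There is a nonzero finite torsion spectrum $V$ such that, for $j\geq1$, the map
\[
{\rm can}\colon V\otimes X_j^{hC_{p^j}}\longrightarrow V\otimes(X_j^{tC_p})^{hC_{p^{j-1}}}
\]
is zero on homotopy groups above a uniform degree.
\end{proposition}
\begin{proof}
Let $V''$ be finite of type $n+1$. Then $\pi_*(V''\otimes e)$ is finitely generated over $e_*$ and $u$-power torsion, hence bounded. Choose a bound $d\geq0$ for both $\End(V'')\otimes e^{h\Delta}$ and $\End(V'')\otimes\kappa^{h\Delta}$. The unit of each extends uniquely over $\tau_{\leq d}\Sph$. Take $V'$ and $\epsilon$ from Lemma~\ref{lem:epsilon} and put $V=V'\otimes V''$. We obtain a class $\epsilon\in\pi_*(\End(V)\otimes e^{h\Delta})$. By uniqueness, its image in $\End(V)\otimes\kappa^{h\Delta}$ is the constant class given by the lemma.

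There are $C_{p^j}$-equivariant maps $S^1_+\otimes e^{h\Delta}\to\THH(e^{h\Delta})\to X_j$. Let $\mathbb C$ be the standard representation of the circle. The boundary map $S^{\mathbb C-1}\to S^1_+$ and multiplication by $\epsilon$ give an equivariant $X_j$-linear composite
\[
\nu\colon S^{\mathbb C-1}\otimes\Sigma^{|\epsilon|}V\otimes X_j\longrightarrow S^1_+\otimes\Sigma^{|\epsilon|}V\otimes X_j\longrightarrow V\otimes X_j,
\]
whose underlying map is multiplication by $\sigma\epsilon$. We claim that its cofiber is uniformly bounded.

We have $X_j\otimes_e\kappa\simeq\THH(\kappa;N)$. The Postnikov filtration of $N$ gives a multiplicative spectral sequence from $\kappa[\mu]\otimes_\kappa\pi_*N$ to its homotopy ring, with finitely many rows. It follows that the map $\pi_*(X_j\otimes_e\kappa)\to\kappa[\mu]$ has nilpotent kernel. It also follows that some power of $\mu$ lifts to a class $\tilde\mu$, and that the source is finite over $\kappa[\tilde\mu]$. After inverting $\tilde\mu$, the image is a graded subfield of $\kappa[\mu^{\pm1}]$. Hence Lemma~\ref{lem:epsilon} shows that $\nu\otimes_e\kappa$ becomes an equivalence when $\tilde\mu$ is inverted, so its cofiber has finite total homotopy. The map $\nu\otimes_e\kappa$ lies in a finite group that is independent of $g$ and $j$. The claim now follows from Lemma~\ref{lem:nak}.

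Above the resulting bound, $\nu$ is surjective on the homotopy groups of homotopy fixed points. But $\nu$ factors through a spectrum with vanishing $C_p$-Tate construction, since $S^1$ is a finite free $C_p$-complex.
\end{proof}

\begin{theorem}\label{thm:LQ}
The fiber of $\TR(e;g)\to L_h^f\TR(e;g)$ is uniformly bounded.
\end{theorem}
\begin{proof}
Smash the defining map $\phi-{\rm can}$ with $V$. Above a uniform degree, $\phi$ is an isomorphism on homotopy by Proposition~\ref{prop:segal}, and ${\rm can}$ is zero by Proposition~\ref{prop:can}. So $V\otimes\TR(e;g)$ is uniformly bounded. By the thick subcategory theorem \cite{HS}, the same holds with $V$ replaced by a generalized Moore spectrum of sufficiently large type $m>h$.

The ring $e^{h\Delta}$ is $T(i)$-acyclic for $i>n$, and $\TR(e;g)$ is a module over its $K$-theory. By Theorem~\ref{thm:purity}, $\TR(e;g)$ is $T(i)$-acyclic for $i>h$. So the fiber in the statement is $T(i)$-acyclic for every $i\geq0$. It agrees with $\TR(e;g)$ after smashing with the Moore spectrum. Apply Lemma~\ref{lem:bock} in turn to the $m$ self-maps that define that spectrum.
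\end{proof}

\section{Detecting One-Forms}\label{sec:forms}

We will show that a class $c$ which dies $T(h)$-locally has $u^lc$ divisible in $\THH$ by a power of $p$ whose exponent grows linearly in $l$. If $\lambda(c)\neq0$, the exponent can only grow logarithmically. We begin with the second statement.

\subsection{Denominators in the untwisted case}

Put $\delta(l)=\lfloor\log_p(l+1)\rfloor$. The next proof uses the even covers of Hahn--Raksit--Wilson \cite{HRW}.

\begin{proposition}\label{prop:growth}
Let $c\in\pi_1\THH(e;\bar e)$. If $u^lc$ is divisible by $p^s$, then $\lambda(c)\in p^{s-2\delta(l)}W$.
\end{proposition}
\begin{proof}
Put $D=MU\otimes e$ and $T=\THH(D/MU)=MU\otimes\THH(e)$. We will construct an $e_*$-linear map
\[
\tilde\lambda\colon\pi_{\rm odd}(T\otimes_e\bar e)\longrightarrow L[u]
\]
that extends $\lambda$ up to sign and sends $\pi_{2l+1}$ into $p^{-2\delta(l)}Wu^l$. The proposition follows by applying it to $u^lc$.

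\emph{A derivation.} We have $D_*=e_*[b_1,b_2,\dots]$, where $b(t)=t+\sum b_it^{i+1}$ satisfies $\log_e=\log_{MU}\circ\, b$. Regard $L[u]$ as a $D_*$-algebra in which $I$ and the $b_i$ vanish. Since $\QQ\otimes D_*=\QQ\otimes MU_*\otimes e_*$, there is a unique $MU_*$-linear derivation $\partial\colon D_*\to L[u]$ that extends $\nabla$ and kills $u$. Differentiating the identity above gives
\[
(\partial\log_e)(t)=\log_e'(t)\,(\partial b)(t).
\]
The series $\log_e'$ is integral and invertible, and the coefficient of $t^i$ in $\log_e$ has denominator dividing $i$. Therefore $p^{\delta(l)}\partial$ is integral in degrees at most $2l$.

\emph{An even cover.} The spectrum $gl_1D$ has even homotopy and $MU$ has even cells. So there is a map $z\to gl_1D$, onto in homotopy, where $z$ is a sum of spectra $\Sigma^{2i}MU$ with $i\geq0$. It gives a map of commutative $MU$-algebras $S=MU[\Omega^\infty z]\to D$. This map is onto in homotopy, because the local ring $D_0$ is generated by its units. Let $J$ be the kernel.

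By Wilson's theorem \cite{Wilson,RW}, the identity component of $\Omega^\infty\Sigma^{2i}MU$ has polynomial homology on even generators. Hence $S_*$ is a polynomial $MU_*$-algebra on even generators, with some generators of degree zero inverted. The ring $D_*$ is a filtered colimit of smooth $\ZZ$-algebras by Popescu's theorem. So the cotangent complex of $S_*\to D_*$ is the cofiber of a surjection of flat modules, and is therefore the flat module $J/J^2$ in degree one.

Let $T_0=\THH(D/S)$. The Postnikov and Hochschild--Kostant--Rosenberg filtrations now show, as in \cite{HRW}, that $\pi_*T_0$ has a multiplicative filtration whose associated graded is the divided power algebra on $\sigma^2(J/J^2)$. In particular $\pi_*T_0$ is even and flat over $D_*$. Rationally it is generated as a $D_*$-algebra by the classes $\sigma^2j$ with $j\in J$.

\emph{Primitives.} Put
\[
U=S\otimes_{\THH(S/MU)}S\simeq S[\Omega^\infty\Sigma^2z].
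\]
This is the tensor of the $MU$-algebra $S$ with the two-sphere, so $U_*$ is a bicommutative Hopf algebra over $S_*$. By Wilson's theorem it is polynomial on generators of positive even degree. Let $\Omega=\Omega^1_{S_*/MU_*}$. Then $\pi_*\THH(S/MU)$ is the exterior algebra on $\sigma\Omega$, so the K\"unneth spectral sequence for $U_*$ starts from the divided power algebra on $\sigma^2\Omega$ and collapses. Thus $U_*/\sigma^2\Omega$ is torsion free, and $\QQ\otimes U_*$ is the symmetric algebra on the primitive classes $\sigma^2\Omega$. It follows that $\sigma^2\Omega$ is the full module of primitives of $U_*$. Let
\[
\rho\colon U_{*+2}\longrightarrow\QQ\otimes\Omega
\]
be the projection to rational indecomposables.

We claim that $p^{\delta(l)}\rho$ is integral on $U_{2i+2}$ for $i\leq l$. Let $w$ be a polynomial generator of degree at most $2l+2$, and let $\ell$ be the rational primitive that agrees with $w$ modulo decomposables. Then $d\ell$ is the invariant differential determined by $dw$, so it is integral. By Euler's formula, $m$ times the part of $\ell$ of polynomial degree $m$ is integral. Only $m\leq l+1$ can occur. So $p^{\delta(l)}\ell$ is an integral primitive and lies in $\sigma^2\Omega$. Since $\rho(w)=\rho(\ell)$, the claim follows.

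\emph{The map $\tilde\lambda$.} We have $T_0=T\otimes_{\THH(S/MU)}S$, so the augmentation $T\to D$ induces a ring map $T_0\to D\otimes_SU$. Passing to cofibers and applying $\partial\rho$ gives
\[
\psi\colon\pi_{*+2}\big((T_0/T)\otimes_e\bar e\big)\longrightarrow L[u].
\]
On $\pi_*T_0$, this is a $D_*$-linear derivation at the augmentation. It sends $\sigma^2j$ to $\partial j=0$ for $j\in J$, so it vanishes. By flatness, $\psi$ vanishes on $\pi_*(T_0\otimes_e\bar e)=\pi_*T_0/I$. The latter is even, so $\psi$ descends through the boundary map to a map $\tilde\lambda$ on $\pi_{\rm odd}(T\otimes_e\bar e)$. For $f\in S_*$, the image of $df$ in $T$ is the boundary of a class of $T_0/T$ that maps to $\pm\sigma^2f$ in $D\otimes_SU$. Hence $\tilde\lambda(df)=\pm\partial f$. The bounds on $\partial$ and $\rho$ give the bound on $\tilde\lambda$.
\end{proof}

\subsection{The twisted case}

\begin{lemma}\label{lem:const}
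Let $M=\tau_{\leq m}(\bar e/p^s)$. The elements $g\in\Delta$ with $M_g\simeq M$ as $e$-bimodules form a subgroup of finite index.
\end{lemma}
\begin{proof}
The spectrum $\kappa\otimes_{e\otimes e}\kappa\simeq\THH(e;\kappa)\otimes_e\kappa$ has finite homotopy groups. Dually, there are finitely many bimodule maps between any two shifts of $\kappa$. Every $M_g$ is built by extensions from the same finite list of shifts of $\kappa$. So the orbit of the equivalence class of $M$ under twisting is finite.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $P'=C_p^n$ and $l=n(p^n-1)s$. The image of the pairing with $b_{P'}$, as a map $(\bar e/p^s)_*(BP')\to(W/p^s)[u]$, contains $p^nu^l$.
\end{lemma}
\begin{proof}
Let $W'$ be the ring of integers of the extension of $L$ generated by the $p$-torsion of $F_0$. It is finite free over $W$, so we may extend scalars to it. A $p$-torsion point $y$ satisfies $y^{l/n}=0$ in $W'/p^s$. The formula
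\[
(x/u)^i\longmapsto y^iu^{l/n-i}
\]
therefore defines a continuous functional $e^*(\CP)\to(W'/p^s)[u]$, that is, a homology class of $\CP$. It kills the ideal generated by the Euler class $[p](x)/u$. By the Gysin sequence, it lifts to $BC_p$. Take the product of these classes over a basis $y_1,\dots,y_n$ of the $p$-torsion. The product pairs with $f\in e^0(BP')=E^0(BP')$ to give $u^lf(y_1,\dots,y_n)$. The point $(y_1,\dots,y_n)$ corresponds to a surjection $\Theta\to P'$, so $b_{P'}$ takes the value $p^n$ there by Theorem~\ref{thm:HKR}.
\end{proof}

For each $g$, use Lemma~\ref{lem:lift} to choose lifts $\tilde u_i\in\pi_0\TR(e;g)$ of the $u_i$, and put
\[
Y(g)=\TR(e;g)/(\tilde u_1,\dots,\tilde u_{n-1}).
\]
For $c\in\pi_1Y(g)$, let $c_0$ be its image in $\pi_1(X_0\otimes_e\bar e)=\pi_1\THH(e;\bar e_g)$.

\begin{theorem}\label{thm:detect}
For every $t\geq0$ there is an element $g\neq1$ of $\Delta$, with $g\equiv1\pmod{p^t}$, that has the following property. If $c\in\pi_1Y(g)$ maps to zero in $\pi_1L_{T(h)}Y(g)$, then $\lambda(c_0)\in p^tW$.
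\end{theorem}
\begin{proof}
For now let $g\neq1$ be arbitrary, write $Y=Y(g)$, and let $c$ be as in the statement. The constants $r_1,\dots,r_4$ below depend only on $p$ and $n$. Put $P=P'\times C_p=C_p^{n+1}$.

By the fracture square, the fiber of $L_h^fY\to L_{T(h)}Y$ is $L_n^f$-local. The image of $c$ comes from this fiber, so Lemma~\ref{lem:rank} gives $p^{r_1}b_Pc=0$ in $\pi_1(L_h^fY)^{BP}$. Thus $p^{r_1}b_Pc$ lifts to $\pi_1Z^{BP}$, where $Z=\fib(Y\to L_h^fY)$. By Theorem~\ref{thm:LQ}, $Z$ has a uniform bound $d\geq1$. The class $b_P$ vanishes on a point, so $b_P^d$ has skeletal filtration at least $d$ and kills $\pi_1Z^{BP}$. Since $b_P^2=p^{n+1}b_P$, we conclude that
\[
p^{r_2}b_P\,c=0\quad\text{in }\pi_1Y^{BP}.
\]

Put $Y_1=X_1/(\tilde u_1,\dots,\tilde u_{n-1})$. Restriction to the diagonal of $C_p\times C_p$ gives a $\Sph^{BC_p}$-linear composite
\[
Y^{BC_p}\longrightarrow(Y_1^{hC_p})^{BC_p}\longrightarrow Y_1^{hC_p}\longrightarrow Y_1^{tC_p}\simeq X_1^{tC_p}\otimes_e\bar e,
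\]
which sends $c$ to $\phi(c_0)$. If $K\leq P$ does not contain the last factor $C_p$, then $C_p$ acts freely on $P/K$, and $[P/K]$ vanishes in $\pi_0(\Sph^{tC_p})^{BP'}$. The remaining terms of $b_P$ add up to $p\,b_{P'}$. Therefore
\[
p^{r_3}b_{P'}\,\phi(c_0)=0\quad\text{in }\pi_1(X_1^{tC_p}\otimes_e\bar e)^{BP'}.
\]
Let $s\geq1$ and $l=n(p^n-1)s$. Pair this relation with the homology class of Lemma~\ref{lem:pair} and use the product on $\bar e/p^s$. We find that $p^{r_4}u^l\phi(c_0)=0$ in $\pi_{2l+1}(X_1^{tC_p}\otimes_e\bar e/p^s)$. By Proposition~\ref{prop:segal}, the fiber of $\phi\otimes_e\bar e/p^s$ has a bound that is independent of both $g$ and $s$. So for all $s$ beyond a uniform threshold,
\begin{equation}\label{eq:div}
p^{r_4}u^lc_0=0\quad\text{in }\pi_{2l+1}\THH(e;\bar e_g/p^s).
\end{equation}

Now fix such an $s$ with $s-r_4-2\delta(l)\geq t$. This is possible because $\delta(l)$ grows logarithmically in $s$. By Lemma~\ref{lem:const}, we can choose $g\neq1$ with $g\equiv1\pmod{p^t}$ and $M_g\simeq M$, where $M=\tau_{\leq2l+1}(\bar e/p^s)$. This equivalence identifies the homotopy of $\THH(e;\bar e_g/p^s)$ with that of $\THH(e;\bar e/p^s)$ through degree $2l+1$, compatibly with $u$. On $\pi_0M$ it is multiplication by a unit, so it preserves $\lambda$ modulo $p^s$ up to a unit.

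Since $\pi_0\THH(e;\bar e)=W$ is torsion free, the image of $c_0$ lifts to a class $c'\in\pi_1\THH(e;\bar e)$. By \eqref{eq:div}, $p^{r_4}u^lc'$ is divisible by $p^s$. Proposition~\ref{prop:growth} gives $\lambda(c')\in p^tW$, and hence $\lambda(c_0)\in p^tW$.
\end{proof}

\section{Calculating the Heisenberg Characters}\label{sec:main}

We first convert Theorem~\ref{thm:detect} into a statement about counting. Let $\Lambda=C_{p^k}$ with $k\geq1$, and suppose that $g\equiv1\pmod{p^k}$. Then $g$ fixes every $\alpha\in\Hom(\Theta,\Lambda)$. For a homomorphism $q\colon H\to\Lambda$ from a finite $p$-group, let $\chi_q(\alpha)$ be the number of classes in $\Hom(\Theta,H)/H$ that lie over $\alpha$ and are fixed by $g$. We write $|q|$ for $|BH\to B\Lambda|$.

\begin{proposition}\label{prop:count}
Let $t$ and $g$ be as in Theorem~\ref{thm:detect}, and let $k\geq1$ satisfy $g\equiv1\pmod{p^k}$. Suppose that $\sum_im_i|q_i|=0$ in $\Sph_{T(h)}^0(B\Lambda)$, with $m_i\in\ZZ$. Then $\chi=\sum_im_i\chi_{q_i}$ has valuation greater than $t-2$ at every surjective $\alpha$.
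\end{proposition}
\begin{proof}
Put $e_\Lambda=\tau_{\geq0}E^{B\Lambda}$. It is a commutative $e$-algebra, free of finite rank. Write
\[
\mathcal O=\pi_0e_\Lambda=E_0[[x]]/[p^k](x),\qquad\overline{\mathcal O}=\mathcal O/I.
\]
Note that $g$ acts trivially on $\overline{\mathcal O}$. Let $\mathcal M$ be the $\infty$-category of $e_\Lambda$-modules that are perfect over $e$. Since $e_*$ is regular of finite dimension, these are the modules whose homotopy is finitely generated over $e_*$.

\emph{From cardinalities to $K$-theory.} Perfect $E$-modules are the dualizable $K(n)$-local $E$-modules. By ambidexterity \cite{CSY1} they are closed under $\pi$-finite limits and colimits, and these agree. Apply Theorem~\ref{thm:descent} to $\mathcal C=\Perf(E)^{hg}$. It shows that $\sum m_i[q_{i*}E]\in K_0(\mathcal C^{B\Lambda})$ maps to zero in $\pi_0L_{T(h)}K(\mathcal C^{B\Lambda})$.

Let $\mathcal B\subseteq\mathcal M^{hg}$ consist of the bounded objects. Their endomorphism spectra are bounded above, hence $T(i)$-acyclic for $i\geq1$. By Theorem~\ref{thm:purity} and passage to filtered colimits, $L_{T(h)}K(\mathcal B)=0$. So $K(\mathcal M^{hg})\to K(\mathcal M^{hg}/\mathcal B)$ is a $T(h)$-equivalence. Taking connective covers is exact modulo bounded objects, so $M\mapsto\tau_{\geq0}M^{h\Lambda}$ is an exact functor $\mathcal C^{B\Lambda}\to\mathcal M^{hg}/\mathcal B$. Let $H_i$ be the source of $q_i$. We conclude that
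\[
m=\sum_im_i[\tau_{\geq0}E^{BH_i}]\in K_0(\mathcal M^{hg})
\]
maps to zero in $\pi_0L_{T(h)}K(\mathcal M^{hg})$.

\emph{The pairing.} The relative tensor product $\mathcal M\otimes\Perf(e_\Lambda)\to\Perf(e)$ is $g$-equivariant and $\Perf(e)$-linear. It induces a $\TR(e;g)$-linear map
\[
K(\mathcal M^{hg})\otimes\TR(e_\Lambda;g)\longrightarrow\TR(e;g).
\]
Reduce this map modulo the $\tilde u_i$. For any class $c'$ of degree one in $\TR(e_\Lambda;g)/(\tilde u_1,\dots,\tilde u_{n-1})$, the product $mc'\in\pi_1Y(g)$ dies $T(h)$-locally. On $\THH$, the pairing with $m$ is an $X_0$-linear map $\tr_m\colon\THH(e_\Lambda;g)\to X_0$. Since $g$ acts trivially on $\overline{\mathcal O}$, we have
\[
\pi_1\big(\THH(e_\Lambda;g)\otimes_e\bar e\big)\cong\Omega^1_{\mathcal O}\otimes_{\mathcal O}\overline{\mathcal O}.
\]
By Lemma~\ref{lem:lift}, $p$ times any element of this group is the image of some $c'$. Theorem~\ref{thm:detect} now gives
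\begin{equation}\label{eq:small}
\lambda\tr_m(f\,dx)\in p^{t-1}W\qquad\text{for all }f\in\overline{\mathcal O}.
\end{equation}

\emph{The trace of a one-form.} We may compute the left side of \eqref{eq:small} after inverting $p$. In degree zero, $\tr_m(f)$ reduces modulo $I$ to the trace of $fg$ on the virtual vector space $\sum m_i\,E^0(BH_i)\otimes_{E_0}L$. By Theorem~\ref{thm:HKR}, this trace is $\sum_\alpha\chi(\alpha)f(\alpha)$. Here $\alpha$ runs over $\Hom(\Theta,\Lambda)$, which is the set of $\overline L$-points of $\overline{\mathcal O}$. In particular $\chi$ is an element of $\overline{\mathcal O}[1/p]$. By $X_0$-linearity,
\[
\lambda\tr_m(f\,df')=\sum_\alpha\chi(\alpha)f(\alpha)\nabla f'\qquad\text{for }f'\in E_0.
\]
The algebra $\mathcal O[1/p]$ is \'etale over $E_0[1/p]$. So the forms $f\,df'$ span after inverting $p$, and $\nabla$ extends uniquely to a derivation $\mathcal O\to\overline{\mathcal O}[1/p]$. Let $\gamma(x)$ be the series obtained by applying $\nabla$ to the coefficients of $[p^k](x)$. The extension sends $x$ to $-\gamma(x)/[p^k]'(x)$. Hence
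\[
\lambda\tr_m(f\,dx)=-\sum_\alpha\frac{\chi(\alpha)\,\gamma(\alpha)\,f(\alpha)}{[p^k]'(\alpha)}.
\]
By Weierstrass preparation and Euler's formula for the inverse different, the dual of $\overline{\mathcal O}$ under the trace pairing is $[p^k]'(x)^{-1}\overline{\mathcal O}$. So \eqref{eq:small} says that $\chi\gamma\in p^{t-1}\overline{\mathcal O}$.

It remains to bound $\gamma(\alpha)$. Write $[p^k]=[p]\circ[p^{k-1}]$. Since $[p]'\equiv0\pmod p$, the chain rule gives $\gamma(x)\equiv(\nabla[p])([p^{k-1}](x))\pmod p$. Also $(\nabla[p])(x)\equiv x^p$ modulo $(p,x^{p+1})$. If $\alpha$ is surjective, then $[p^{k-1}](\alpha)$ has order $p$. Therefore $\gamma(\alpha)$ has valuation $p/(p^n-1)$, which is less than $1$ because $n\geq2$.
\end{proof}

The loss of precision in this proposition does not depend on $k$. We can therefore apply it to the norm of a fixed relation.

\begin{theorem}\label{thm:main}
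Let $h\geq3$ and $a\geq0$. Suppose that finite $p$-groups $G_i$ and integers $m_i$ satisfy $\sum_im_i|BG_i|=0$ in $\pi_0\Sph_{T(h)}$. Then
\[
\sum_im_i\,\frac{\#\Hom(\Gamma_a,G_i)}{\#G_i}=0.
\]
Consequently $|BG|\mapsto\#\Hom(\Gamma_a,G)/\#G$ extends to a ring homomorphism ${\rm ev}_a$ from the subring generated by the cardinalities of finite $p$-groups to $\ZZ$.
\end{theorem}
\begin{proof}
Let $\tau$ be the automorphism of $\ZZ^n$ that adds $p^a$ times the second basis vector to the first and fixes the others. Then $\Gamma_a\cong\ZZ^n\rtimes_\tau\ZZ$. By the orbit-stabilizer theorem, $\#\Hom(\Gamma_a,G)/\#G$ is the number of classes in $\Hom(\ZZ^n,G)/G$ fixed by $\tau$. So the sum in the statement is an integer, which we call $\Sigma$.

Take any $t>a$ such that $p^{t-a}$ kills every $G_i$. Choose $g=1+p^v\theta$ as in Theorem~\ref{thm:detect} and \eqref{eq:g}. Put $k=v-a$ and $\Lambda=C_{p^k}$.

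By Tambara reciprocity, the norm ${\rm N}_1^\Lambda$ is a ring homomorphism modulo transfers from proper subgroups. Those transfers are annihilated by $p-[\Lambda/p\Lambda]$. Applying the norm to our relation and using \eqref{eq:norm}, we obtain
\[
\sum_im_i\big(p\,|q_i|-|q_i'|\big)=0\quad\text{in }\Sph_{T(h)}^0(B\Lambda).
\]
Here $q_i\colon G_i\wr\Lambda\to\Lambda$ is the projection, and $q_i'$ is its restriction to the preimage of $p\Lambda$.

Let $\alpha\colon\Theta\to\Lambda$ be surjective, with kernel $\Theta'$. Then $\chi_{q_i'}(\alpha)=0$. Given a lift $\beta$ of $\alpha$ to $G_i\wr\Lambda$, restrict it to $\Theta'$ and project to the factor $G_i$ indexed by the identity of $\Lambda$. By Shapiro's lemma, this identifies $G_i^\Lambda$-conjugacy classes of lifts with $\Hom(\Theta',G_i)/G_i$. These are also the $(G_i\wr\Lambda)$-conjugacy classes, since the image of $\beta$ centralizes $\beta$ and surjects onto $\Lambda$. So $\chi_{q_i}(\alpha)$ is the number of classes in $\Hom(\Theta',G_i)/G_i$ fixed by $g$.

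We now choose $\alpha$. Identify $\Theta$ with $W$. By \eqref{eq:g}, the elements $w_1=1$ and $w_2=\theta$ extend to a $\ZZ_p$-basis $w_1,\dots,w_n$. After subtracting multiples of $w_1$, we may assume that $\theta w_i$ has zero $w_2$-coordinate for $i\geq3$. Let $\alpha$ be the $w_2$-coordinate modulo $p^k$. Then $\Theta'$ has the basis $w_1,p^kw_2,w_3,\dots,w_n$. The operator $g-1=p^{k+a}\theta$ sends $w_1$ to $p^a(p^kw_2)$, and it sends the other basis vectors into $p^k\Theta'$. Thus $g$ acts on $\Theta'/p^k\Theta'$ as $\tau$.

Since $p^k$ kills $G_i$, it follows that $\chi_{q_i}(\alpha)=\#\Hom(\Gamma_a,G_i)/\#G_i$. By Proposition~\ref{prop:count}, $p\Sigma$ has valuation greater than $t-2$. As $t$ can be arbitrarily large, $\Sigma=0$. The last assertion follows because both $|BG|$ and $\#\Hom(\Gamma_a,G)/\#G$ are multiplicative in $G$.
\end{proof}

We can now read off the promised primes.

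\begin{corollary}\label{cor:primes}
Let $h\geq3$, and let $R$ be $\Sph_{T(h)}$ or $L_h^f\Sph$. If a $p$-subgroup $C\leq G$ is a quotient of some $\Gamma_a$, then $\sI_R\subseteq\fp_{C,0}$. Equivalently, $\QQ\otimes\Phi^C\underline R\neq0$.
\end{corollary}
\begin{proof}
There is a ring map $L_h^f\Sph\to\Sph_{T(h)}$, so it is enough to treat the latter. Put
\begin{equation}\label{eq:eps}
\varepsilon_C=\int_{BC}b_C=\sum_{K\leq C}\mu(K,C)\,\#K\,|BK|.
\end{equation}
By M\"obius inversion, ${\rm ev}_a(\varepsilon_C)$ is the number of surjections $\Gamma_a\to C$, which is nonzero. So $b_C$ has infinite order, and Lemma~\ref{lem:support} applies.
\end{proof}

\begin{corollary}\label{cor:artin}
With $R$ as above, restriction to the Abelian subgroups of a finite group $G$ is injective on $\QQ\otimes R^0(BG)$ if and only if the Sylow $p$-subgroups of $G$ are Abelian.
\end{corollary}
\begin{proof}
Restriction to a Sylow $p$-subgroup is injective because $R$ is $p$-local. If that subgroup is not Abelian, choose a minimal non-Abelian subgroup $C$ of it. Any two noncommuting elements generate $C$. Its commutator subgroup lies in two distinct maximal subgroups, both Abelian, and so is central. Hence $C$ is a quotient of $\Gamma_0$. The element $\tr_C^G(b_C)\in A(G)$ restricts to zero on every Abelian subgroup. Its mark at $C$ is nonzero, so by Corollary~\ref{cor:primes} no nonzero multiple of it lies in $\sI_R$.
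\end{proof}

\begin{corollary}\label{cor:nil}
For $h\geq3$, the element $|BC_p|-p^{h-1}$ is not nilpotent in $\QQ\otimes\pi_0\Sph_{T(h)}$. In particular, the kernel of $\pi_0\Sph_{T(h)}\to\pi_0\Sph_{K(h)}$ is not a nil ideal.
\end{corollary}
\begin{proof}
The map ${\rm ev}_0$ sends this element to $p^{h-2}-p^{h-1}\neq0$. Its image in Lubin--Tate theory of height $h$ is zero, so some power of it vanishes in $\pi_0\Sph_{K(h)}$ \cite{CSY2}.
\end{proof}

\begin{corollary}\label{cor:idem}
For $h\geq3$, the ring $\QQ\otimes\pi_0\Sph_{T(h)}$ has infinitely many idempotents.
\end{corollary}
\begin{proof}
Fix $j\geq1$, and consider the subalgebra spanned by the $|BC|$ with $C$ Abelian and killed by $p^j$. By \eqref{eq:eps}, it is also spanned by the corresponding $\varepsilon_C$. If $C$ has rank greater than $h$, then $b_C$ is a rational multiple of its product with a pullback of $b_{C_p^{h+1}}$. So $\varepsilon_C$ vanishes rationally by Lemma~\ref{lem:rank}, and the subalgebra is finite dimensional. The homomorphisms ${\rm ev}_0,\dots,{\rm ev}_j$ are distinct on it, since ${\rm ev}_a|BC_{p^j}|=p^{j(h-2)+a}$ for $a\leq j$. It therefore contains $j+1$ nonzero orthogonal idempotents.
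\end{proof}

\section{Directions for Further Investigation}\label{sec:further}

We have not determined all the subgroups $C$ with $\sI_{\Sph_{T(h)}}\subseteq\fp_{C,0}$. Among $p$-groups, they include the quotients of the $\Gamma_a$ and are constrained by Remark~\ref{rmk:upper}. We expect that Theorem~\ref{thm:main} holds for $\ZZ^{h-1}\rtimes\ZZ$ with any unipotent action. A natural approach is to replace $\Lambda$ by an Abelian group of higher rank, which would require a version of Proposition~\ref{prop:growth} for forms of higher degree. One can ask the same question for every torsion-free nilpotent group of Hirsch length $h$.

Height two also remains open. Our argument uses a deformation parameter $u_1$ and a non-scalar automorphism $g$, and Lubin--Tate theory of height one has neither. It would be interesting to know whether the kernel of $\pi_0\Sph_{T(2)}\to\pi_0\Sph_{K(2)}$ is a nil ideal.

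\begin{thebibliography}{99}\small

\bibitem{BHNNNS} T.~Barthel, M.~Hausmann, N.~Naumann, T.~Nikolaus, J.~Noel, and N.~Stapleton. The Balmer spectrum of the equivariant homotopy category of a finite abelian group. \emph{Invent. Math.} 216, 2019.

\bibitem{BSSW} T.~Barthel, T.~M. Schlank, N.~Stapleton, and J.~Weinstein. On the rationalization of the $K(n)$-local sphere. arXiv:2402.00960.

\bibitem{BMCSY1} S.~Ben-Moshe, S.~Carmeli, T.~M. Schlank, and L.~Yanovski. Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory. arXiv:2309.07123.

\bibitem{BMCSY2} S.~Ben-Moshe, S.~Carmeli, T.~M. Schlank, and L.~Yanovski. Chromatic cardinalities via redshift. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{BHLS} R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank. $K$-theoretic counterexamples to Ravenel's telescope conjecture. arXiv:2310.17459.

\bibitem{BHLM} R.~Burklund, M.~Hausmann, I.~Levy, and L.~Meier. Periodicity in $G$-spectra. arXiv:2612.04707.

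\bibitem{CCMQSV} M.~E. Calle, D.~Chan, D.~Mehrle, J.~D. Quigley, B.~Spitz, and D.~Van Niel. The spectrum of the Burnside Tambara functor. arXiv:2506.10727.

\bibitem{CG} M.~Calle and S.~Ginnett. The spectrum of the Burnside Tambara functor of a cyclic group. arXiv:2011.04729.

\bibitem{CLMPZ} J.~A. Campbell, J.~A. Lind, C.~Malkiewich, K.~Ponto, and I.~Zakharevich. $K$-theory of endomorphisms, the TR-trace, and zeta functions. arXiv:2005.04334.

\bibitem{CSY1} S.~Carmeli, T.~M. Schlank, and L.~Yanovski. Ambidexterity in chromatic homotopy theory. \emph{Invent. Math.} 228, 2022.

\bibitem{CSY2} S.~Carmeli, T.~M. Schlank, and L.~Yanovski. Ambidexterity and height. \emph{Adv. Math.} 385, 2021.

\bibitem{CMNN} D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel. Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.

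\bibitem{EKMM} A.~D. Elmendorf, I.~Kriz, M.~A. Mandell, and J.~P. May. \emph{Rings, Modules, and Algebras in Stable Homotopy Theory}. Amer. Math. Soc., 1997.

\bibitem{GH} P.~G. Goerss and M.~J. Hopkins. Moduli spaces of commutative ring spectra. In \emph{Structured Ring Spectra}. Cambridge Univ. Press, 2004.

\bibitem{Gross} B.~H. Gross. On canonical and quasi-canonical liftings. \emph{Invent. Math.} 84, 1986.

\bibitem{HRW} J.~Hahn, A.~Raksit, and D.~Wilson. A motivic filtration on the topological cyclic homology of commutative ring spectra. arXiv:2206.11208.

\bibitem{HW} J.~Hahn and D.~Wilson. Redshift and multiplication for truncated Brown--Peterson spectra. \emph{Ann. of Math.} 196, 2022.

\bibitem{HKR} M.~J. Hopkins, N.~J. Kuhn, and D.~C. Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem{HS} M.~J. Hopkins and J.~H. Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148, 1998.

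\bibitem{KMN} A.~Krause, J.~McCandless, and T.~Nikolaus. Polygonic spectra and TR with coefficients. arXiv:2302.07686.

\bibitem{LMMT} M.~Land, A.~Mathew, L.~Meier, and G.~Tamme. Purity in chromatically localized algebraic $K$-theory. \emph{J. Amer. Math. Soc.} 37, 2024.

\bibitem{LM} A.~Lindenstrauss and R.~McCarthy. On the Taylor tower of relative $K$-theory. \emph{Geom. Topol.} 16, 2012.

\bibitem{MR} M.~Mahowald and C.~Rezk. Brown--Comenetz duality and the Adams spectral sequence. \emph{Amer. J. Math.} 121, 1999.

\bibitem{MNN} A.~Mathew, N.~Naumann, and J.~Noel. Derived induction and restriction theory. \emph{Geom. Topol.} 23, 2019.

\bibitem{M
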